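\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[Properness and half-space theorems]{Properness and half-space theorems for parabolic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete, embedded, parabolic minimal surface of $\R^3$ with compact, possibly empty, boundary is proper. This settles the embedded Calabi--Yau problem for parabolic surfaces, with no assumption on the genus, the ends or the curvature. We also prove that two parabolic minimal surfaces without boundary intersect unless they lie in parallel planes. Neither of them is required to be proper, complete or of bounded curvature.

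The proofs use the global maximum principle and the integration by parts that are available on Neumann parabolic manifolds with boundary. The first is applied to the square root of the distance between two surfaces, and the second to the part of a surface that lies close to an unstable minimal domain.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to show that a condition on the conformal type can replace the usual topological and curvature assumptions in two classical questions on minimal surfaces of $\R^3$: whether a complete embedded surface is proper, and whether two surfaces must intersect.\bigskip

The point of view comes from the work of D. Impera, S. Pigola and A.G. Setti \cite{IPS}. They showed that on a manifold with boundary which is parabolic in the Neumann sense one can use the maximum principle and integrate by parts much as on a compact space, and they deduced height estimates and slice theorems in Riemannian products. We use these tools on pieces of a minimal surface that are cut out by its position relative to another surface, or relative to itself. Nothing is known about the geometry of such pieces, but they inherit the cut-off functions that express Neumann parabolicity.

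By a \emph{minimal surface} we mean a smooth immersion $X:M\to\R^3$ with zero mean curvature. The surface $M$ carries the induced metric, it may have a smooth boundary $\partial M$, and it is connected unless otherwise stated. We do not assume that it is orientable. The minimal surface is \emph{embedded} if $X$ is injective, \emph{complete} if $M$ is a complete metric space, and \emph{proper} if $X$ is a proper map. Its \emph{limit set} is the closed set
\[
\mathcal{L}(X)=\{y\in\R^3: X(q_j)\to y\text{ for some divergent sequence }q_j\in M\}.
\]
Thus $X$ is proper if and only if $\mathcal{L}(X)=\emptyset$. The symbol $\dist$ always denotes the Euclidean distance.

\begin{definition}\label{def_par}
The surface $M$ is parabolic if there are functions $\eta_j\in Lip_c(M)$, with $0\leq\eta_j\leq1$, such that on each compact set $\eta_j=1$ for large $j$, and
\[
\int_M|\nabla\eta_j|^2\to0.
\]
The $\eta_j$ are not required to vanish on $\partial M$.
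\end{definition}

This says that compact sets have zero capacity. By \cite[Theorem 1.5]{IPS}, it is equivalent to the constancy of all weak Neumann subsolutions of the Laplace equation that are bounded above. It depends only on the conformal structure, and it means that the Brownian motion of $M$, reflected at the boundary, is recurrent; see \cite{Gr}.\bigskip

The embedded Calabi--Yau problem asks which complete embedded minimal surfaces are proper. For immersions there is no such rigidity, as shown by L. Jorge and F. Xavier \cite{JX} and by N. Nadirashvili \cite{Na}. Embedded surfaces are known to be proper if they have bounded curvature \cite{BJO,Ro}, finite topology \cite{CM1}, positive injectivity radius \cite{MR1}, or finite genus and countably many ends \cite{MPR2}. See \cite{AMT} for a recent result in $\R^4$ under bounded geometry. All these theorems control either the genus or the local geometry, and without such control non-proper examples are expected; see \cite{MP}. Our main result needs neither.

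\begin{theorem}[Properness]\label{th_proper}
Let $X:M\to\R^3$ be a complete, embedded minimal surface with compact, possibly empty, boundary. If $M$ is parabolic, then $X$ is proper.
\end{theorem}

Let $B^M_R(o)$ denote the intrinsic ball. The volume test for parabolicity, \cite{Gr}, \cite[Theorem 0.6]{IPS}, gives at once the following

\begin{corollary}\label{cor_area}
A complete, embedded minimal surface with compact, possibly empty, boundary is proper provided
\[
\frac{R}{\Area B^M_R(o)}\notin L^1(+\infty).
\]
\end{corollary}

For quadratic area growth and empty boundary, compare the equivalence of intrinsic and extrinsic area bounds in \cite{Fl}. The corollary also allows a growth such as $R^2\log R$, and Theorem \ref{th_proper} itself involves no growth condition.\bigskip

The second question originates in the strong half-space theorem of D. Hoffman and W. Meeks \cite{HM}: two properly immersed minimal surfaces without boundary intersect unless they are parallel planes. Properness can be replaced by completeness and bounded curvature, \cite{BJO,Ro}. R. Neel \cite{Ne} studied the problem for parabolic surfaces. By coupling Brownian motions, he proved that a non-flat parabolic minimal surface is at distance zero from every stochastically complete one. This leaves open whether two parabolic surfaces actually meet. G.P. Bessa, L. Jorge and L. Pessoa \cite{BJP} obtained an intersection when one surface is parabolic and the other is complete with bounded curvature. We answer the question in general.

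\begin{theorem}[Strong half-space theorem]\label{th_half}
Let $X:M\to\R^3$ and $Y:N\to\R^3$ be parabolic minimal surfaces without boundary. If $X(M)\cap Y(N)=\emptyset$, then $X(M)$ and $Y(N)$ lie in two distinct parallel planes.
\end{theorem}

The surfaces may be incomplete, and their images may be dense. Since deleting a discrete set preserves parabolicity, they may also have branch points. In particular, the theorem applies to any two non-constant conformal harmonic maps $\C\to\R^3$.

The first step of the proof is a statement on surfaces with boundary. It is a counterpart, for surfaces which need not be proper, of the maximum principle at infinity of W. Meeks and H. Rosenberg \cite{MR2}.

\begin{theorem}[Maximum principle at infinity]\label{th_mp}
Let $X:M\to\R^3$ and $Y:N\to\R^3$ be parabolic minimal surfaces with disjoint images and arbitrary, possibly empty, boundaries. Then, for every $p_1\in M$ and $q_1\in N$, the distance between $X(M)$ and $Y(N)$ equals
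\begin{equation}\label{eq_mp}
\min\Big\{\dist\big(X(\partial M\cup\{p_1\}),Y(N)\big),\ \dist\big(X(M),Y(\partial N\cup\{q_1\})\big)\Big\}.
\end{equation}
\end{theorem}

If both boundaries are non-empty, we can take $p_1$ and $q_1$ on them and obtain the usual formulation.

To deal with limit sets we need a version in which one surface is replaced by a closed set. The next definition is a form of B. White's notion of $(2,0)$-set, \cite{Wh}.

\begin{definition}
A closed set $L\subset\R^3$ is a barrier if the following holds. Whenever $G$ is a $C^2$ function near a point $y\in L$, with $\nabla G(y)\neq0$, and $G|_L$ has a local minimum at $y$, the trace of $\Hess G(y)$ on the plane $\nabla G(y)^\perp$ is non-negative.
\end{definition}

\begin{theorem}[Mean convex domains]\label{th_convex}
Let $L\neq\emptyset$ be a barrier and let $X:M\to\R^3\setminus L$ be a parabolic minimal surface without boundary. Then $X(M)$ lies in a plane, and the component of $\R^3\setminus L$ that contains it is a half-space or a slab. In particular:
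\begin{enumerate}
\item[(a)] a domain $\Omega\neq\R^3$ with $C^2$ mean convex boundary which contains $X(M)$ is a half-space or a slab;
\item[(b)] a parabolic minimal surface and a properly immersed one, both without boundary, intersect unless they lie in parallel planes.
\end{enumerate}
\end{theorem}

This was known for complete surfaces of finite total curvature \cite{ADFL}, and for parabolic surfaces when the obstacle has bounded curvature or a tubular neighborhood of positive radius \cite{BJP,Fo}.

Part of the proof of Theorem \ref{th_proper} works beyond the parabolic case. We say that a complete surface has \emph{subexponential area growth} if
\[
\liminf_{R\to+\infty}R^{-1}\log\Area B_R^M(o)\leq0.
\]

\begin{theorem}[No self-accumulation]\label{th_subexp}
Let $X:M\to\R^3$ be a complete, embedded minimal surface without boundary and with subexponential area growth. Then $\mathcal{L}(X)$ is a barrier and is disjoint from $X(M)$. In particular, $X$ is a proper embedding into the open set $\R^3\setminus\mathcal{L}(X)$.
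\end{theorem}

Two facts are behind these results. The first is that the square root of the distance between two minimal surfaces behaves like a superharmonic function, whatever their curvature. The corresponding property of the logarithm of the distance underlies \cite{Ne} and \cite{ADFL}. The gain is that the square root is bounded below, so that parabolicity can be used even when the distance is not bounded away from zero. We work with two-point functions, for which see \cite{Bre}; differential inequalities for the distance between minimal hypersurfaces are also studied in \cite{CM2}. The second fact is that a parabolic minimal surface cannot come close to an interior point of an unstable minimal domain without meeting the domain. For laminations, this corresponds to the stability of limit leaves, \cite{MPR1}. Here the approaching sheets have no curvature bound and need not be graphs, and a weighted integration by parts takes the place of a limit of graphs.\bigskip

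The paper is organized as follows. Section \ref{sec_cut} collects the consequences of parabolicity that we need. Section \ref{sec_mp} contains the two-point inequality and the proofs of Theorems \ref{th_mp} and \ref{th_convex}. In Section \ref{sec_unstable} we study minimal surfaces near an unstable domain and prove Theorem \ref{th_half}. Section \ref{sec_limit} deals with limit sets and with Theorems \ref{th_proper} and \ref{th_subexp}. In the Appendix we show by examples that the assumptions cannot be dropped, and we say what remains open.

\section{Cut-off functions \& equilibrium potentials}\label{sec_cut}

The functions $\eta_j$ of Definition \ref{def_par} can be restricted to a closed subsurface with boundary and lifted to a finite covering, so both inherit parabolicity. We denote by $\widehat M$ the orientable double covering of $M$ if $M$ is non-orientable, and we put $\widehat M=M$ otherwise. Then $\widehat M$ is a connected, two-sided minimal surface with the same image as $M$.

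We recall the following from \cite[Proposition 1.2 and Theorem 1.5]{IPS}; orientability plays no role there. Let $M$ be parabolic and let $B\Subset\Int M$ be a smooth open disk. There are an exhaustion of $M$ by relatively compact open sets $\Omega_j\supset\overline B$ and an increasing sequence of continuous functions $0\leq h_j\leq1$, the equilibrium potentials, with these properties: $h_j=1$ on $\overline B$, $h_j=0$ outside $\Omega_j$, $h_j$ is harmonic in $(\Omega_j\setminus\overline B)\cap\Int M$, and $\int_M|\nabla h_j|^2\to0$. The limit of the $h_j$ has zero weak gradient, so it equals $1$ almost everywhere. By Harnack's theorem, $h_j\to1$ at every point of $\Int M\setminus\overline B$.

The first lemma is the form in which we use the Ahlfors maximum principle of \cite{IPS}. It is suited to functions of two variables.

\begin{lemma}\label{lem_psi}
Let $X:M\to\R^3$ be a parabolic minimal surface, let $B$ be as above, and let $p_0\in\Int M\setminus\overline B$. Given $\Lambda,\varepsilon>0$, there are an open set $\Omega\subset\Int M$, containing $p_0$ and relatively compact in $M$, and a function $0\leq\psi\in C^0(\overline\Omega)\cap C^\infty(\Omega)$ such that
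\[
\left\{
\begin{array}{ll}
\Delta\psi<0 & \text{on }\Omega\\
\psi\geq\Lambda & \text{on }\overline\Omega\setminus(\Omega\cup\partial M\cup\overline B)\\
\psi(p_0)<\varepsilon. &
\end{array}
\right.
\]
\end{lemma}

\begin{proof}
Fix $j$ such that $p_0\in\Omega_j$ and $\Lambda(1-h_j(p_0))<\varepsilon$. Put $\Omega=(\Omega_j\setminus\overline B)\cap\Int M$ and
\[
\psi=\Lambda(1-h_j)+\theta\Big(\max_{\overline\Omega}|X|^2-|X|^2\Big).
\]
Since $\Delta|X|^2=4$, any sufficiently small $\theta>0$ will do.
\end{proof}

The second lemma will be applied to inequalities obtained by integration by parts. The case of subexponential growth is the familiar relation between growth and spectrum; see \cite{Bro}.

\begin{lemma}\label{lem_gap}
Let $M$ be parabolic, or complete with subexponential area growth. Let $K\subset M$ be compact, and let $\mu$ be a non-negative measure with bounded density with respect to the area. Assume that, for some $C>0$,
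\begin{equation}\label{eq_gap}
\int_M\varphi^2\,d\mu\leq C\int_M|\nabla\varphi|^2\,d\mu
\end{equation}
for every $\varphi\in Lip_c(M)$ vanishing near $K$. Then $\mu(M)<+\infty$. If $K=\emptyset$, then $\mu=0$.
\end{lemma}

\begin{proof}
Choose $\chi\in Lip_c(M)$ with $0\leq\chi\leq1$ and $\chi=1$ near $K$, taking $\chi=0$ if $K=\emptyset$. For $\eta\in Lip_c(M)$ with $0\leq\eta\leq1$, we insert $\varphi=\eta(1-\chi)$ into (\ref{eq_gap}) and get
\[
\int_M\eta^2d\mu\leq2C\int_M|\nabla\eta|^2d\mu+C',\qquad C'=\mu(\supp\chi)+2C\int_M|\nabla\chi|^2d\mu.
\]
Since $C'=0$ when $K=\emptyset$, it is enough to prove that $\mu(M)\leq C'$. If $M$ is parabolic, take $\eta=\eta_j$ and let $j\to+\infty$.

In the other case, let $m(R)=\mu(B_R^M(o))$, and let $\eta$ be the $1$-Lipschitz radial function equal to $1$ on $B^M_R(o)$ and to $0$ outside $B^M_{R+1}(o)$. Then $m(R)\leq2C(m(R+1)-m(R))+C'$, that is,
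\[
m(R+1)-C'\geq\Big(1+\frac1{2C}\Big)(m(R)-C').
\]
If $m(R)>C'$ for some $R$, then $m$ grows exponentially. So does the area, a contradiction.
\end{proof}

Finally, we record a simple fact on flat surfaces.

\begin{lemma}\label{lem_flat}
Let $X:M\to\R^3$ be a parabolic minimal surface without boundary whose image lies in a plane $P$. Then $X(M)$ meets every simple arc of $P$. In particular, it is dense in $P$.
\end{lemma}

\begin{proof}
The complement of a compact simple arc in $P\cup\{\infty\}$ is conformally a disk. If $X(M)$ omitted the arc, the real part of the Riemann map would pull back to a non-constant bounded harmonic function on $M$.
\end{proof}

\section{Maximum principles \& mean convex domains}\label{sec_mp}

\subsection{A two-point inequality}

We extend the Euclidean product and all Hessians to complex vectors by bilinearity, and we write $|Z|^2=\langle Z,\overline Z\rangle$. A vector $\xi=v_1+iv_2$ is \emph{null} if $|v_1|=|v_2|$ and $v_1\perp v_2$. If $v_1,v_2$ lie in a plane $\Pi$ and $Q$ is a symmetric bilinear form, then
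\begin{equation}\label{eq_null}
Q(\xi,\overline\xi)=Q(v_1,v_1)+Q(v_2,v_2)=\tfrac12|\xi|^2\tr_\Pi Q.
\end{equation}
Throughout this section,
\[
f(z)=|z|^{1/2},\qquad z\in\R^3.
\]

\begin{lemma}\label{lem_alg}
Let $\Pi_1,\Pi_2\subset\R^3$ be planes through the origin and let $z\neq0$. There are non-zero null vectors $\xi\in\Pi_1\otimes\C$ and $\zeta\in\Pi_2\otimes\C$ such that $Z=\xi-\zeta$ satisfies
\[
\Hess f(z)(Z,\overline Z)\leq0.
\]
\end{lemma}

\begin{proof}
Let $e=z/|z|$. We have
\[
\Hess f(z)(Z,\overline Z)=\tfrac12|z|^{-3/2}\Big(|Z|^2-\tfrac32|\langle Z,e\rangle|^2\Big).
\]
If $\Pi_1=\Pi_2$, take $\xi=\zeta$. Otherwise, let $E_0$ be a unit vector in $\Pi_1\cap\Pi_2$ and let $m_k\in\Pi_k$ be a unit vector orthogonal to $E_0$. We can complete $E_0$ to an orthonormal basis $E_0,E_1,E_2$ in such a way that
\[
m_1=aE_1+bE_2,\qquad m_2=aE_1-bE_2,\qquad a,b>0,\quad a^2+b^2=1.
\]
Let $V_\pm\subset\C^3$ be the complex span of the null vectors $E_0+im_1$ and $E_0\pm im_2$. Then $\{E_2,E_0+iaE_1\}$ and $\{E_1,E_0+ibE_2\}$ are Hermitian orthogonal bases of $V_+$ and $V_-$, respectively. Writing $e_k=\langle e,E_k\rangle$, we see that the Hermitian projections $Z_\pm$ of $e$ onto $V_\pm$ satisfy
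\[
|Z_+|^2=e_2^2+\frac{e_0^2+a^2e_1^2}{1+a^2},\qquad|Z_-|^2=e_1^2+\frac{e_0^2+b^2e_2^2}{1+b^2}.
\]
Therefore
\[
(1+a^2)|Z_+|^2+(1+b^2)|Z_-|^2=2.
\]
The two weights add up to $3$, so one of the projections, say $Z$, has $|Z|^2\geq2/3$. Since $\langle Z,e\rangle=|Z|^2$, we obtain
\[
|\langle Z,e\rangle|^2\geq\tfrac23|Z|^2>0,
\]
which gives the required inequality. By construction, $Z=\xi-\zeta$ with null vectors $\xi\in\Pi_1\otimes\C$ and $\zeta\in\Pi_2\otimes\C$. Every null vector $v$ satisfies $|\langle v,e\rangle|^2\leq\frac12|v|^2$. Hence $Z$ is not null, and neither $\xi$ nor $\zeta$ vanishes.
\end{proof}

\begin{remark}
In probabilistic terms, $\xi$ and $\zeta$ describe a coupling of Brownian motions on the two planes, in the spirit of \cite{Ne}. We allow $|\xi|\neq|\zeta|$, so that the two motions may run at different speeds. This is harmless, because parabolicity is conformally invariant.
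\end{remark}

\subsection{Maximum principles at infinity}

We identify the tangent planes of a minimal surface with their images in $\R^3$.

\begin{proof}[Proof (of Theorem \ref{th_mp})]
The distance between the surfaces is at most (\ref{eq_mp}). Suppose that it is strictly smaller. Since (\ref{eq_mp}) is continuous in $p_1$ and $q_1$, we may assume that these are interior points. We can then find interior points $p_0,q_0$, small disks $B\ni p_1$ and $B'\ni q_1$, and numbers $\Lambda,\varepsilon>0$ such that
\[
f(X(p_0)-Y(q_0))+2\varepsilon<\Lambda,
\]
while
\[
f(X(p)-Y(q))\geq\Lambda\quad\text{if }p\in\partial M\cup\overline B\text{ or }q\in\partial N\cup\overline{B'}.
\]
In particular, $p_0\notin\overline B$ and $q_0\notin\overline{B'}$. Let $(\Omega,\psi)$ and $(\Omega',\psi')$ be given by Lemma \ref{lem_psi} on $M$ and $N$, and consider
\[
F(p,q)=f(X(p)-Y(q))+\psi(p)+\psi'(q)
\]
on the compact set $\overline\Omega\times\overline{\Omega'}$. We have $F(p_0,q_0)<\Lambda$, whereas $F\geq\Lambda$ outside $\Omega\times\Omega'$. So $F$ attains its minimum at a point $(p,q)\in\Omega\times\Omega'$. It is smooth there, because $z=X(p)-Y(q)\neq0$.

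Apply Lemma \ref{lem_alg} to $T_pM$, $T_qN$ and $z$, and put $V=(\xi,\zeta)$. By (\ref{eq_null}), the Hessian of $F$ in the product metric satisfies
\begin{align*}
\Hess F(V,\overline V)={}&\Hess f(z)(Z,\overline Z)+\tfrac12|\xi|^2\big(\langle\nabla f(z),\Delta X\rangle+\Delta\psi\big)\\
&+\tfrac12|\zeta|^2\big(-\langle\nabla f(z),\Delta Y\rangle+\Delta\psi'\big).
\end{align*}
Since $\Delta X=\Delta Y=0$, the right-hand side is negative. This is impossible at a minimum.
\end{proof}

The same argument applies when the second surface is replaced by a barrier.

\begin{proposition}\label{prop_barrier}
Let $L\neq\emptyset$ be a barrier and let $X:M\to\R^3\setminus L$ be a parabolic minimal surface. Then, for every $p_1\in M$,
\[
\dist(X(M),L)=\dist\big(X(\partial M\cup\{p_1\}),L\big).
\]
\end{proposition}

\begin{proof}
Suppose that the left-hand side is smaller. Choose $p_0$, $B$, $\Lambda$, $\Omega$ and $\psi$ as in the previous proof, with $L$ in place of $Y(N)$. Since $L$ is closed and $f$ is proper, the function
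\[
F(p,y)=f(X(p)-y)+\psi(p)
\]
attains its minimum over $\overline\Omega\times L$ at some $(p,y)$. The minimum is less than $\Lambda$, so $p\in\Omega$. Put $z=X(p)-y\neq0$ and apply Lemma \ref{lem_alg} to $\Pi_1=T_pM$, $\Pi_2=z^\perp$ and $z$. The real and imaginary parts of $\zeta$ are linearly independent. Hence there is a real linear map $T:\R^3\to T_pM$ whose complexification sends $\zeta$ to $\xi$. For $x\in\R^3$ near $y$, define
\[
G(x)=F\big(\exp_pT(x-y),\,x\big).
\]
Then $G|_L$ has a local minimum at $y$. The differential of $F(\cdot,y)$ vanishes at $p$, so $\nabla G(y)=-\nabla f(z)$ is a non-zero multiple of $z$. The map $x\mapsto(\exp_pT(x-y),x)$ sends lines through $y$ to geodesics of $M\times\R^3$. Therefore
\[
\tfrac12|\zeta|^2\tr_{z^\perp}\Hess G(y)=\Hess G(\zeta,\overline\zeta)=\Hess f(z)(Z,\overline Z)+\tfrac12|\xi|^2\Delta\psi<0,
\]
which contradicts the definition of a barrier.
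\end{proof}

\subsection{Parabolic surfaces in mean convex domains}

\begin{proof}[Proof (of Theorem \ref{th_convex})]
Let $\delta=\dist(\cdot,L)$. By Proposition \ref{prop_barrier}, $\delta$ is constant on every parabolic minimal surface without boundary that misses $L$. In particular, $\delta\circ X\equiv d>0$.

Fix $p\in M$ and a vector $\tau$ with $|\tau|=d$ and $X(p)+\tau\in L$. For $0\leq\theta<1$, the translate $X+\theta\tau$ misses $L$ and has distance $(1-\theta)d$ from it at $p$, hence at every point. Letting $\theta\to1$, we get $X(q)+\tau\in L$ for all $q\in M$. The open ball of radius $d$ centered at $X(q)+\tau$ is thus disjoint from $X(M)$, and $X(q)$ lies on its boundary. It follows that $\tau$ is normal to $M$ at $q$. So $X(M)$ lies in a plane $P$, and $\delta\equiv d$ on $P$ by Lemma \ref{lem_flat}.

Let $S$ be the largest open slab or half-space that contains $P$ and misses $L$. Since planes are parabolic, $\delta$ is constant on each plane in $S$. By continuity, it is constant on each boundary plane of $S$, and this constant is zero by maximality. Thus $\partial S\subset L$, and $S$ is a component of $\R^3\setminus L$.

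To prove (a), we check that $L=\R^3\setminus\Omega$ is a barrier. If $G|_L$ has a local minimum at $y$ and $\nabla G(y)\neq0$, then $y\in\partial\Omega$ and $\nabla G(y)$ is normal to $\partial\Omega$ and points out of $\Omega$. The mean curvature vector $\mathbf H$ of $\partial\Omega$ is zero or points into $\Omega$. Hence, at $y$,
\[
0\leq\Delta_{\partial\Omega}G=\tr_{\nabla G^\perp}\Hess G+\langle\nabla G,\mathbf H\rangle\leq\tr_{\nabla G^\perp}\Hess G.
\]
The same computation, with $\mathbf H=0$, shows that the image $L$ of a proper minimal surface $Y:N\to\R^3$ without boundary is a barrier. If it misses $X(M)$, it contains a plane parallel to $P$. The height of $Y$ over this plane is a harmonic function that vanishes on a set of positive area, hence everywhere. This proves (b).
\end{proof}

\section{Unstable domains \& the strong half-space theorem}\label{sec_unstable}

\subsection{Minimal surfaces near an unstable domain}

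Let $X:\Sigma\to\R^3$ be a two-sided minimal surface with unit normal $\nu$ and second fundamental form $A$. By an \emph{unstable domain} we mean a compact, connected, smooth domain $D\subset\Int\Sigma$ on which the first Dirichlet eigenvalue of $-\Delta-|A|^2$ is negative. Suppose that some $\varphi\in Lip_c(\Int\Sigma)$ satisfies
\begin{equation}\label{eq_unstable}
\int_\Sigma|\nabla\varphi|^2<\int_\Sigma|A|^2\varphi^2.
\end{equation}
Then every point of $\Int\Sigma$ is an interior point of an unstable domain: take any $D$ whose interior contains the point and $\supp\varphi$.

In the next proposition nothing is assumed on the geometry or the conformal type of $N$, and the test functions need not vanish on $\partial N$.

\begin{proposition}\label{prop_lens}
Let $D$ be an unstable domain, let $p\in\Int D$, and let $b>0$. There is $r=r(D,p,b)>0$ with the following property. Let $Y:N\to\R^3$ be a possibly disconnected minimal surface such that
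\[
Y(N)\cap X(D)=\emptyset,\qquad\dist(Y(\partial N),X(D))\geq b,
\]
the second condition being void if $\partial N=\emptyset$. Then there is a non-negative measure $\mu$ on $N$, whose density is bounded and is positive on $\{q:|Y(q)-X(p)|<r\}$, such that (\ref{eq_gap}) holds on $N$, for some $C>0$ and all $\varphi\in Lip_c(N)$.
\end{proposition}

\begin{proof}
We divide the proof into four steps. The letter $C$ denotes constants that depend only on $D$.\smallskip

\noindent\emph{Step 1: a strict subsolution on $D$.} Let $J=\Delta_D+|A|^2$, and let $v$ be the first Dirichlet eigenfunction of $D$. Thus $v>0$ in $\Int D$ and $Jv=\lambda v$ with $\lambda>0$. By the boundary point lemma, $\nabla v\neq0$ on $\partial D$. For small $\kappa>0$,
\[
J(v+\kappa v^2)=\lambda v+2\kappa|\nabla v|^2+\kappa(2\lambda-|A|^2)v^2\geq\tfrac\lambda2v+2\kappa|\nabla v|^2,
\]
and the last expression is positive on all of $D$. After scaling, we obtain $u\in C^\infty(D)$ and $c>0$ such that
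\begin{equation}\label{eq_u}
0<u\leq1\ \text{ in }\Int D,\qquad u=0\ \text{ on }\partial D,\qquad Ju\geq c\ \text{ on }D.
\end{equation}

\noindent\emph{Step 2: the part of $N$ that lies over $D$.} Fix $s_0>0$ so that
\[
\Phi(x,s)=X(x)+s\nu(x)
\]
is a local diffeomorphism near the compact set $D\times[-s_0,s_0]$. This set is covered by finitely many open sets, say $m$, on each of which $\Phi$ is injective. We endow it with the flat metric pulled back by $\Phi$, and we regard $u$ and $|A|^2$ as functions on it that do not depend on $s$. Let $0<t_0<\min\{b,s_0/2\}$, to be chosen in Step 3, and define
\[
W=\big\{(x,s,q):\ x\in\Int D,\ 0<s<2t_0u(x),\ q\in\Int N,\ \Phi(x,s)=Y(q)\big\}.
\]
This is a smooth surface, possibly empty. The projection $(x,s,q)\mapsto q$ is a local diffeomorphism with at most $m$ points in each fiber, and we give $W$ the metric pulled back from $N$. Then $(x,s,q)\mapsto(x,s)$ is an isometric minimal immersion. From now on, $\nabla$, $\Div$ and $\Delta$ refer to $W$, and $\Hess$ is the Hessian of the flat ambient metric.

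Let $n$ be a local unit normal of $W$. Its component orthogonal to $\partial_s$ has length $|\nabla s|$. By minimality, the Laplacian on $W$ of an ambient function is the trace of its Hessian on $n^\perp$. If $\pm k$ are the principal curvatures of $D$, the eigenvalues of $\Hess s$ are $-k/(1-sk)$, $k/(1+sk)$ and $0$, the last one in the direction $\partial_s$. Since $|A|^2=2k^2$,
\begin{equation}\label{eq_s}
\Delta s=-\frac{2k^2s}{1-k^2s^2}-\Hess s(n,n)\leq-|A|^2s+C|\nabla s|^2.
\end{equation}
The trace of $\Hess u$ on $n^\perp$ is a smooth function of $(x,s,n)$ on a compact set. It equals $\Delta_Du(x)$ when $s=0$ and $n=\pm\partial_s$. Hence
\begin{equation}\label{eq_lapu}
\Delta u\geq\Delta_Du-C(s+|\nabla s|).
\end{equation}

\noindent\emph{Step 3: a weighted differential inequality.} On $W$, put
\[
t=s/u\in(0,2t_0),\qquad w=-\log t=\log u-\log s.
\]
A direct computation gives
\[
\Div(u^2\nabla w)=u\Delta u-\frac{u^2}{s}\Delta s+u^2|\nabla w|^2.
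\]
Using (\ref{eq_s}) and (\ref{eq_lapu}), we deduce
\[
\Div(u^2\nabla w)\geq uJu+u^2|\nabla w|^2-Cu\Big(s+|\nabla s|+\frac{|\nabla s|^2}{t}\Big).
\]
Now $s\leq t$ and $\nabla s=t(\nabla u-u\nabla w)$, with $|\nabla u|\leq C$. So the last bracket is at most $Ct(1+u^2|\nabla w|^2)$. By (\ref{eq_u}),
\[
\Div(u^2\nabla w)\geq(c-Ct)u+(1-Ct)u^2|\nabla w|^2.
\]
We choose $t_0$, depending only on $D$ and $b$, so small that
\begin{equation}\label{eq_w}
\Div(u^2\nabla w)\geq\frac c2u+\frac12u^2|\nabla w|^2\quad\text{on }W.
\end{equation}

\noindent\emph{Step 4: integration by parts.} Let $\vartheta=\min\{1,(w+\log t_0)_+\}$. This is a non-decreasing function of $w$, positive exactly where $t<t_0$. Take $\varphi\in Lip_c(N)$ and lift it to $W$. The function $\vartheta\varphi^2$ vanishes outside the compact set
\[
\big\{(x,s,q):\ x\in D,\ 0\leq s\leq t_0u(x),\ q\in\supp\varphi,\ \Phi(x,s)=Y(q)\big\}.
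\]
We claim that this set is contained in $W$. Indeed, at each of its points $s>0$, because $Y(N)$ misses $X(D)$. Hence $u(x)>0$ and $x\in\Int D$. Moreover $q\notin\partial N$, because $s\leq t_0<b$.

We can therefore multiply (\ref{eq_w}) by $\vartheta\varphi^2$ and integrate by parts with no boundary terms. Since $\langle\nabla\vartheta,\nabla w\rangle\geq0$,
\begin{align*}
\int_W\vartheta\varphi^2\Big(\frac c2u+\frac12u^2|\nabla w|^2\Big)&\leq-2\int_W\vartheta u^2\varphi\langle\nabla\varphi,\nabla w\rangle\\
&\leq\int_W\vartheta u^2\Big(\frac12\varphi^2|\nabla w|^2+2|\nabla\varphi|^2\Big).
\end{align*}
Recalling that $u\leq1$, we obtain
\[
\int_W\varphi^2\,\vartheta u\leq\frac4c\int_W|\nabla\varphi|^2\,\vartheta u.
\]
Let $\mu_+$ be the push-forward to $N$ of the measure on $W$ with density $\vartheta u$. It satisfies (\ref{eq_gap}), and its density is at most $m$. Define $\mu_-$ in the same way with $-\nu$ in place of $\nu$, using the same $t_0$, and let $\mu=\mu_++\mu_-$.

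The set $\Phi(\{x\in\Int D,\ |s|<t_0u(x)\})$ is open, so it contains a ball centered at $X(p)$ whose radius $r$ depends only on $D$, $p$ and $b$. If $Y(q)$ lies in this ball, then $Y(q)=\Phi(x,s)$ with $0<|s|<t_0u(x)$. Hence the density of $\mu$ is positive at $q$.
\end{proof}

Combining the proposition with Lemma \ref{lem_gap}, for $K=\emptyset$, we get the following

\begin{corollary}\label{cor_lens}
Let $D$ be an unstable domain and let $p\in\Int D$. There is $r>0$ such that every parabolic minimal surface without boundary that misses $X(D)$ stays at distance at least $r$ from $X(p)$.
\end{corollary}

\subsection{The strong half-space theorem}

\begin{proof}[Proof (of Theorem \ref{th_half})]
Passing to $\widehat M$ and $\widehat N$, we may assume that both surfaces are two-sided. Let $d=\dist(X(M),Y(N))\geq0$. By Theorem \ref{th_mp}, after exchanging the surfaces if necessary, there is $p\in M$ such that $\dist(X(p),Y(N))=d$. Choose $\tau$ with $|\tau|=d$ and $X(p)+\tau\in\overline{Y(N)}$.

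Suppose that $M$ is not flat. Then (\ref{eq_unstable}) holds with $\varphi=\eta_j$ for large $j$, so $p$ is an interior point of an unstable domain $D$. For $0\leq\theta<1$, the parabolic surface $Y-\theta\tau$ misses $X(M)$. Indeed, if $d=0$ it coincides with $Y$, and otherwise its distance from $X(M)$ is at least $(1-\theta)d$. On the other hand, its distance from $X(p)$ is at most $(1-\theta)d$. For $\theta$ close to $1$, this contradicts Corollary \ref{cor_lens}.

Thus $X(M)$ lies in a plane $P$. The height $h$ of $Y$ over $P$ is harmonic on $N$. If $h$ is not constant, then by parabolicity it takes both signs, and its zero set contains a smooth arc. The image of a short subarc is a simple arc of $P$ that misses $X(M)$, against Lemma \ref{lem_flat}. So $h$ is constant. The constant is not zero, for otherwise $Y(N)$ would again contain an arc of $P$.
\end{proof}

\section{Limit sets \& properness}\label{sec_limit}

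\subsection{The limit set}

We first show that the limit set is a barrier. Embeddedness is not needed here, and this is the place where completeness is essential.

\begin{proposition}\label{prop_limit}
Let $X:M\to\R^3$ be a complete minimal surface with compact, possibly empty, boundary. If $M$ is parabolic or has subexponential area growth, then $L=\mathcal{L}(X)$ is a barrier.
\end{proposition}

\begin{proof}
Suppose not. Then there are $y\in L$ and a $C^2$ function $G$ with $G(y)=0$ and $\nabla G(y)\neq0$, such that $G\geq0$ on $L$ near $y$ and the trace of $\Hess G(y)$ on $\nabla G(y)^\perp$ is negative. Put
\[
g(x)=-G(x)+kG(x)^2-|x-y|^4.
\]
At $y$, the trace of $\Hess g$ on a plane $\Pi$ is $-\tr_\Pi\Hess G+2k|\nabla G^\Pi|^2$, where $\nabla G^\Pi$ is the projection onto $\Pi$. The first term is positive for $\Pi$ close to $\nabla G(y)^\perp$. For the other planes, $|\nabla G^\Pi|$ is bounded away from zero. Hence, for large $k$, the trace is positive on every plane. We can thus find $r,c>0$ such that, on the closed Euclidean ball $\overline{\mathbb{B}}_r(y)$,
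\[
\tr_\Pi\Hess g\geq c\ \text{ for all }\Pi,\qquad g(x)\leq-|x-y|^4\ \text{ for }x\in L.
\]

On $U=X^{-1}(\mathbb{B}_r(y))\cap\Int M$, the bounded function $v=g\circ X+r^4/2$ satisfies $\Delta v\geq c$. The closed set
\[
K=\partial M\cup\{q\in M:|X(q)-y|=r,\ g(X(q))\geq-r^4/2\}
\]
is compact. Indeed, a divergent sequence in it would produce a point of $L\cap\partial\mathbb{B}_r(y)$ where $g\geq-r^4/2$. If $\varphi\in Lip_c(M)$ vanishes near $K$, then $v_+\varphi^2$ has compact support in $U$. Integrating by parts,
\[
c\int_Uv_+\varphi^2\leq-\int_{\{v>0\}}\big(\varphi^2|\nabla v|^2+2v\varphi\langle\nabla v,\nabla\varphi\rangle\big)\leq\sup_Uv_+\int_Uv_+|\nabla\varphi|^2.
\]
Lemma \ref{lem_gap} shows that $\int_Uv_+<+\infty$. Since $g(y)=0$, it follows that $X^{-1}(\mathbb{B}_{2\rho}(y))$ has finite area for some $\rho>0$.

On the other hand, there is a divergent sequence $q_j$ with $|X(q_j)-y|<\rho$. By completeness, we may assume that the intrinsic balls $B^M_\rho(q_j)$ are pairwise disjoint and relatively compact in $\Int M$. They all lie in $X^{-1}(\mathbb{B}_{2\rho}(y))$. Let $a(R)$ be the area of $B^M_R(q_j)$. Integrating $\Delta|X-X(q_j)|^2=4$ and using the co-area formula, we get $4a(R)\leq2Ra'(R)$ for almost every $R<\rho$. Thus $a(R)/R^2$ is non-decreasing, and each of the balls has area at least $\pi\rho^2$. This is a contradiction.
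\end{proof}

Embeddedness enters through the next result.

\begin{proposition}\label{prop_self}
Let $X:M\to\R^3$ be a complete, embedded minimal surface with compact, possibly empty, boundary, which is parabolic or has subexponential area growth. If (\ref{eq_unstable}) holds on $\widehat M$ for some $\varphi\in Lip_c(\Int\widehat M)$, then
\[
X(\Int M)\cap\mathcal{L}(X)=\emptyset.
\]
\end{proposition}

\begin{proof}
Let $p\in\Int M$, and let $D\subset\widehat M$ be an unstable domain containing a lift of $p$ in its interior. Choose a smooth, relatively compact open set $O\subset M$ that contains $\partial M$ and the projection of $D$. Then $N=M\setminus O$ is a surface with compact boundary. Since $X$ is injective, $X(N)$ misses the image of $D$, and $X(\partial N)$ is at a positive distance from it.

Proposition \ref{prop_lens}, applied to $Y=X|_N$, gives a radius $r$ and a measure $\mu$ on $N$. Extend $\mu$ by zero to $M$. Every $\varphi\in Lip_c(M)$ restricts to an element of $Lip_c(N)$, so (\ref{eq_gap}) holds on $M$ with $K=\emptyset$. By Lemma \ref{lem_gap}, $\mu=0$. Hence $X(N)$ stays at distance at least $r$ from $X(p)$. Every divergent sequence of $M$ eventually lies in $N$, and so $X(p)\notin\mathcal{L}(X)$.
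\end{proof}

\subsection{Properness}

We use two classical results. A complete, two-sided minimal surface with compact boundary and finite total curvature is proper, \cite{Os,JM}. A complete, two-sided minimal surface without boundary on which (\ref{eq_unstable}) never holds is flat, \cite{dCP,FS}.

\begin{proof}[Proof (of Theorem \ref{th_proper})]
If $\int_{\widehat M}|A|^2<+\infty$, then $\widehat M$, and hence $M$, is proper. Assume that the integral is infinite. Let $\eta_j$ be the cut-off functions of $\widehat M$, and fix $\chi\in Lip_c(\widehat M)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\partial\widehat M$. The functions $\varphi_j=\eta_j(1-\chi)$ have bounded energy, whereas $\int|A|^2\varphi_j^2\to+\infty$. So (\ref{eq_unstable}) holds for large $j$.

Suppose, by contradiction, that $L=\mathcal{L}(X)\neq\emptyset$. By Propositions \ref{prop_limit} and \ref{prop_self}, $L$ is a barrier and is disjoint from $X(\Int M)$. Let $M'\subset\Int M$ be obtained by removing a relatively compact open collar of $\partial M$, with $M'=M$ if $\partial M=\emptyset$. Then $M'$ is a connected parabolic surface with compact boundary, and its image misses $L$. Fix $p_1\in M'$. Proposition \ref{prop_barrier} yields
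\[
\dist(X(M'),L)=\dist\big(X(\partial M'\cup\{p_1\}),L\big).
\]
The right-hand side is positive, being the distance between a compact set and a disjoint closed set. The left-hand side is zero, because $L$ lies in the closure of $X(M')$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_subexp})]
If $M$ is flat, it is a plane and $\mathcal{L}(X)=\emptyset$. Otherwise (\ref{eq_unstable}) holds on $\widehat M$ for some $\varphi$, and we apply Propositions \ref{prop_limit} and \ref{prop_self}.
\end{proof}

\appendix

\section{The role of the assumptions \& some examples}

None of the following assumptions can be removed from Theorem \ref{th_proper}.

\begin{enumerate}
\item[(i)] \emph{Embeddedness.} The universal covering of the catenoid is a complete conformal minimal immersion of $\C$. It is parabolic and not proper.

\item[(ii)] \emph{Completeness.} A catenoid with one point removed is embedded and parabolic, but not proper.

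\item[(iii)] \emph{Compactness of the boundary.} Take a thin closed band around a spiral of infinite length in the unit disk of a plane. It is a complete, embedded, flat surface with boundary. It has finite area, so it is parabolic, and it is bounded and non-compact.

\item[(iv)] \emph{Codimension one.} For $a>0$, consider the holomorphic curve
\[
X_a:\C\to\C^2=\R^4,\qquad X_a(z)=\big(e^z,\,ae^{-\sqrt2z}\big).
\]
It is injective, complete and parabolic. It is not proper, being bounded on the imaginary axis.
\end{enumerate}

The image of $X_a$ lies in $\{|w_1|^{\sqrt2}|w_2|=a\}$, so the curves $X_a$ are pairwise disjoint. Theorem \ref{th_half} therefore fails in $\R^4$ as well. In $\R^3$, it is not enough that one of the two surfaces be parabolic and the other complete: the non-flat complete surface of \cite{JX} lies in a slab, and so it misses a plane.

We do not settle the embedded Calabi--Yau problem for non-parabolic surfaces. What our results say about a complete, embedded, non-proper minimal surface without boundary is that it must carry a positive Green function, and that it can accumulate on itself only if its area grows at least exponentially. We do not know whether, in Theorem \ref{th_subexp}, a non-empty limit set must consist of one or two parallel planes.

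\end{document}
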